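\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Exp}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\Maj}{\mathfrak M}
\newcommand{\Min}{\mathfrak m}
\newcommand{\barr}{\mathfrak b}
\newcommand{\one}[1]{\mathbf 1\left\{#1\right\}}

\begin{document}

\title{The maximum of the characteristic polynomial of a random permutation
matrix, beyond leading order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the maximum on the unit circle of the log--modulus of the
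characteristic polynomial of a random $N\times N$ permutation matrix, whose
leading order was found by Cook and Zeitouni. For the uniform measure, and for
every Ewens measure, we express this maximum in terms of the number of cycles
up to an error $o(\log\log N)$. Its fluctuations are Gaussian of order
$\sqrt{\log N}$, and its $\log\log N$ correction is strictly larger than the
usual one for log--correlated fields. The proof adapts the tilted second moment
argument of Holcomb and Paquette for the $\text{Sine}_\beta$ process, with
oscillatory sums over cycle lengths in place of oscillatory integrals.
\end{abstract}

Fix $\theta>0$, and sample a permutation of $N$ letters with probability
proportional to $\theta^{K_N}$, where $K_N$ is its number of cycles. This is
the Ewens measure, and $\theta=1$ gives the uniform measure. The associated
permutation matrix $P_N$ has characteristic polynomial
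\[
  \chi_N(z)=\det(I-zP_N)=\prod_{\text{cycles }c}\bigl(1-z^{|c|}\bigr).
\]
Our subject is the random variable $M_N=\max_{|z|=1}\log|\chi_N(z)|$.

For a Haar unitary matrix, Fyodorov, Hiary and Keating \cite{FHK} predicted
that the corresponding maximum is $\log N-\frac34\log\log N$ plus a term that
converges in law. This was proved in stages \cite{ABB,PZ1,CMN,PZ2}. For
permutation matrices, $\log|\chi_N|$ is again asymptotically Gaussian at typical
points \cite{HKOS,DZ}, but its tails are not Gaussian and its correlations
depend on Diophantine properties of the points. Cook and Zeitouni \cite{CZ}
proved for $\theta=1$ that $M_N/\log N$ converges in probability to an explicit
constant $x_0\approx0.652$. To our knowledge, this is the best previous result on
$M_N$. It leaves open the lower order terms, the size of the fluctuations and
the limit law.

The answer involves two constants. For the first, let
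\[
  \lambda(b)=\log\int_0^1|1-e^{2\pi iu}|^b\,du
  =\log\frac{\Gamma(1+b)}{\Gamma(1+b/2)^2}.
\]
The function $b\lambda'(b)-\lambda(b)$ increases strictly from $0$ to $\infty$ on
$[0,\infty)$, so there is a unique $\beta>0$ with
\begin{equation}\label{eq:beta}
  \beta\lambda'(\beta)-\lambda(\beta)=1/\theta .
\end{equation}
Put $\lambda_*=\lambda(\beta)>0$, $\sigma=\beta\sqrt{\lambda''(\beta)}$ and
$\rho=1/(\theta\sigma)$.

The second constant is a persistence exponent. Mallein and Mi\l o\'s \cite{MM1}
proved that for each $\rho>0$ there is a deterministic
$\gamma=\gamma(\rho)\in(\frac12,\infty)$ with the following property. If $B$ and
$W$ are independent standard Brownian motions and $0<b_1<b_2<\infty$, then
almost surely as $T\to\infty$
\begin{equation}\label{eq:MM}
  \Pr\left(\min_{v\le T}(B_v-\rho W_v)\ge-1,\
  b_1<\frac{B_T-\rho W_T}{\sqrt T}<b_2\ \Big|\ W\right)=T^{-\gamma+o(1)},
\end{equation}
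and the same holds without the condition at time $T$. Set
\[
  a=2\gamma(\rho)+\tfrac12>\tfrac32 .
\]

\begin{theorem}\label{thm:main}
For every $\theta>0$,
\begin{equation}\label{eq:main}
  M_N=\frac1\beta\log N+\frac{\lambda_*}{\beta}K_N
  -\frac{a+\varepsilon_N}{\beta}\log\log N,
\end{equation}
where $\varepsilon_N\to0$ in probability. Consequently
\begin{equation}\label{eq:clt}
  \frac{M_N-\theta\lambda'(\beta)\log N}{\sqrt{\log N}}
  \xrightarrow[N\to\infty]{(d)}
  \mathcal N\left(0,\frac{\theta\lambda_*^2}{\beta^2}\right).
\end{equation}
\end{theorem}

\noindent For uniform permutations, $\beta\approx11.75$,
$\lambda'(\beta)=x_0\approx0.652$, and the limiting standard deviation is
$\lambda_*/\beta\approx0.567$. The unitary picture thus fails in two ways. The
maximum is not tight around any deterministic sequence. Also, once the number
of cycles is accounted for, the correction is strictly larger than the value
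$\frac3{2\beta}\log\log N$ suggested by Bramson's theorem \cite{Bramson}.

Our method comes from the work of Holcomb and Paquette \cite{HP} on the maximum
deviation of the $\text{Sine}_\beta$ counting function. (Our $\beta$ is a tilting
parameter and is unrelated to theirs.) They do not couple their field to a
Gaussian one. They weight each location by an exponential martingale, and they
use a single bound on oscillatory integrals to control both the tilted process
and the decoupling of two locations. The second moment then needs a crude
estimate for nearby pairs and a fine estimate for the others. We follow this
plan, with the oscillation supplied by averaging $e^{2\pi i\ell t}$ over a cycle
length $\ell$.

Several other ideas are borrowed. The reduction to Poisson cycle counts and the
division of the circle into major and minor arcs are used in \cite{CZ}, although
we need no result of that paper. Discarding the coarsest scales in a second
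moment is a device of Kistler \cite{Kistler}. The form of \eqref{eq:main},
including the combination $2\gamma+\frac12$, is the one found in \cite{MM2} for
branching random walks in a time--inhomogeneous random environment. Cook and Gu
\cite{CG} have announced that such branching walks describe the subleading
behavior of the maximum for a related class of Poissonian trigonometric
polynomials. The analogy is therefore theirs; we know their work only through
its announcement.

\subsection*{Heuristic}

We first separate the rough sizes of the cycles from their exact lengths. Let
$S=(S_1<S_2<\cdots)$ be a Poisson process of rate $\theta$ on $(0,\infty)$, with
counting function $\Pi(s)=\#\{j:S_j\le s\}$. Let $H_l=\sum_{1\le \ell<2^l}1/\ell$.
Given $S$, sample independent integers $\ell_j$ as follows: if
$H_{l-1}<S_j\le H_l$, then
\begin{equation}\label{eq:ell}
  \Pr(\ell_j=\ell\mid S)=\frac1{\ell\,(H_l-H_{l-1})},\qquad 2^{l-1}\le\ell<2^l .
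\end{equation}
By the marking theorem, the counts $\#\{j:\ell_j=\ell\}$ are independent Poisson
variables of mean $\theta/\ell$. Since $l\log2\le H_l\le1+l\log2$, we have
\begin{equation}\label{eq:size}
  e^{S_j}/6\le\ell_j\le2e^{S_j}.
\end{equation}

On $\T=\R/\Z$ define the probability density
\[
  w(u)=e^{-\lambda_*}|1-e^{2\pi iu}|^\beta\le2^\beta .
\]
For a sequence $u=(u_j)$ in $\T$ and $0\le r\le s$, put
\begin{equation}\label{eq:EV}
  \cE_{r,s}(u)=\prod_{j:\,r<S_j\le s}w(u_j),\qquad
  V_{r,s}(u)=s-r-\log\cE_{r,s}(u).
\end{equation}
For $t\in\T$, let $\ell t$ denote the sequence $(\ell_jt)$, and abbreviate
$\cE_{r,s}(\ell t)$ and $V_{r,s}(\ell t)$ to $\cE_{r,s}(t)$ and $V_{r,s}(t)$.

\begin{proposition}\label{prop:reduce}
There are integers $n=n(N)=\log N+o(\log\log N)$ and couplings of the
permutation with $(S_j,\ell_j)_j$ for which
\[
  \frac{\beta M_N-\lambda_*K_N-\log\max_t\cE_{0,n}(t)}{\log\log N}
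  \xrightarrow[N\to\infty]{\Pr}0 .
\]
\end{proposition}

\noindent The proof is given in Section~\ref{sec:tools}. It reduces
\eqref{eq:main} to
\begin{equation}\label{eq:goal}
  \frac{\log\max_t\cE_{0,n}(t)-n}{\log n}\xrightarrow[n\to\infty]{\Pr}-a .
\end{equation}

Here is why one should expect \eqref{eq:goal}. Condition on $S$. For typical
$t$, the angles $\ell_jt$ are independent and nearly uniform, so
$s\mapsto\cE_{0,s}(t)$ is nearly a martingale of mean one. Tilting by it gives
the angles the density $w$, and \eqref{eq:beta} says that $V_{0,s}$ then has no
linear drift. The function $\cE_{0,s}$ has integral of order one and varies on
the scale $e^{-s}$, so no $V_{0,s}(t)$ can fall far below zero. Now divide $\T$
into $e^n$ arcs. The expected number of arcs where $V$ stays positive and
$V_{0,n}\approx y$ is about $e^y$ times the tilted probability of this event.

Under the tilt, $V$ is a centered random walk plus a function of $S$. That
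function is frozen by the conditioning, and it acts as the wall in
\eqref{eq:MM}. Staying positive costs $n^{-\gamma}$ at each end of the time
interval, and joining the two ends costs $n^{-1/2}$. The least attainable $y$
should therefore be $a\log n$.

\begin{remark}
In \cite{HP} the path is confined to a tube of tilted probability close to one,
so the constraint can be dropped in the fine two point estimate. Our constraint
has probability about $n^{-a}$ and cannot be dropped. We therefore need to
compare the angles with uniform ones up to a small \emph{multiplicative} error.
Proposition~\ref{prop:smooth} does this. It also treats every approximate
relation $kt+k't'\approx0$ in the same way as $t\approx t'$.
\end{remark}

\section{Background tools}\label{sec:tools}

We write $\|u\|$ for the distance from $u$ to $\Z$, $\Exp_S$ for expectation
given $S$, and $\cF_s$ for the $\sigma$--field generated by all of $S$ and by
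the $\ell_j$ with $S_j\le s$. Constants $c,C,C_0,C_1$ depend only on $\theta$
unless we say otherwise. We fix $\delta\in(0,\frac14)$, which is sent to zero
only at the very end, and set
\begin{equation}\label{eq:mp}
  m=\lceil n^\delta\rceil,\qquad p=\lceil(4a+4)(1+1/\beta)\rceil .
\end{equation}
The abbreviation w.h.p.\ means with probability tending to one. We often use
that a deterministic interval of length $x\to\infty$ contains between
$\theta x/2$ and $2\theta x$ points of $S$ w.h.p.

Bernstein's inequality for the derivative of a polynomial gives the following
fact. If $P$ has degree at most $d$, where $d\ge1$, then
\begin{equation}\label{eq:bernstein}
  |P(e^{2\pi it})|\ge\tfrac12\max_{|z|=1}|P(z)|
  \quad\text{for all $t$ in some arc of length }\frac1{2\pi d}.
\end{equation}

\subsection*{Delayed proof of the Poisson reduction}

\begin{proof}[Proof of Proposition~\ref{prop:reduce}]
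By \cite{ABT}, if $b=o(N)$, then the total variation distance between the
numbers of cycles of lengths $\ell=1,\dots,b$ and independent Poisson variables
of means $\theta/\ell$ tends to zero. Let $\omega=(\log\log N)^{1/3}$, choose $l$
with $2^l\le N/\omega<2^{l+1}$, and take $n=\lfloor H_l\rfloor$. Then
$n=\log(N/\omega)+O(1)$. We can couple so that w.h.p.\ the cycle lengths below
$2^l$ are exactly the $\ell_j$ with $S_j\le H_l$. On this event
\[
  \chi_N(z)=P(z)\prod_{q=1}^k(1-z^{L_q}),\qquad
  P(z)=\prod_{S_j\le n}(1-z^{\ell_j}).
\]
The $k$ extra factors come from the points of $S$ in $(n,H_l]$ and from the at
most $2\omega$ cycles of length at least $2^l$. So w.h.p.\ $k\le3\omega$, and
$cN/\omega\le L_q\le N$ by \eqref{eq:size}.

Each extra factor has modulus at most $2$ on the circle. In the other direction,
let $I$ be the arc given by \eqref{eq:bernstein} for $P$ with $d=N$. The set of
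$t\in I$ with $\|L_qt\|\le x$ has measure at most $2x/L_q$. If $x$ is a small
enough constant times $\omega^{-2}$, these $k$ sets do not cover $I$. Since
$|1-e^{2\pi iu}|\ge4\|u\|$, we obtain
\[
  \Bigl|M_N-\log\max_{|z|=1}|P(z)|\Bigr|\le C\omega\log\omega=o(\log\log N).
\]
Finally, $\log\max_t\cE_{0,n}(t)=\beta\log\max_{|z|=1}|P(z)|-\lambda_*(K_N-k)$.
\end{proof}

\subsection*{Oscillatory sums}

Sums of $e^{2\pi i\ell u}$ over consecutive integers $\ell$ have modulus at most
$1/(2\|u\|)$. The weights in \eqref{eq:ell} are decreasing, and the largest is at
most $12e^{-S_j}$, because $H_l-H_{l-1}\ge\frac12$. Summation by parts gives
\begin{equation}\label{eq:osc}
  \bigl|\Exp_Se^{2\pi i\ell_ju}\bigr|\le\frac{6e^{-S_j}}{\|u\|}.
\end{equation}
This plays the role of the oscillatory integral estimate of \cite{HP}.

Let $\Lambda\ge4$ be an integer. A \emph{$\Lambda$--noise} is a random variable
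with density $\Lambda(1-\Lambda|x|)_+$, independent of everything else. For
$d\in\{1,2\}$, call $\mathbf t\in\T^d$ \emph{$(j,\Lambda)$--resonant} if
\[
  \|\mathbf k\cdot\mathbf t\|<\Lambda^3e^{-S_j}
  \quad\text{for some }\mathbf k\in\Z^d\text{ with }0<|\mathbf k|_\infty\le\Lambda^4 .
\]

\begin{proposition}\label{prop:smooth}
The $(j,\Lambda)$--resonant points of $\T^d$ have Lebesgue measure at most
$18\Lambda^{11}e^{-S_j}$. If $\mathbf t$ is not $(j,\Lambda)$--resonant and
$\boldsymbol\zeta$ is a vector of $d$ independent $\Lambda$--noises, then, given
$S$, the vector $\ell_j\mathbf t+\boldsymbol\zeta$ has a density $f$ on $\T^d$ with
$\sup|f-1|\le8/\Lambda$.
\end{proposition}

\begin{proof}
There are at most $9\Lambda^8$ choices of $\mathbf k$. For each of them,
$\mathbf k\cdot\mathbf t$ is uniform on $\T$ when $\mathbf t$ is uniform on
$\T^d$. This proves the first claim.

A $\Lambda$--noise has Fourier coefficients
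$\nu_k=\bigl(\frac{\sin(\pi k/\Lambda)}{\pi k/\Lambda}\bigr)^2\ge0$. They satisfy
$\sum_k\nu_k=\Lambda$ and $\sum_{|k|>\Lambda^4}\nu_k\le\Lambda^{-2}$. The Fourier
coefficient of the law of $\ell_j\mathbf t+\boldsymbol\zeta$ at $\mathbf k$ is
$\nu_{k_1}\cdots\nu_{k_d}\,\Exp_Se^{-2\pi i\ell_j\mathbf k\cdot\mathbf t}$. By
\eqref{eq:osc}, the moduli of the coefficients with
$0<|\mathbf k|_\infty\le\Lambda^4$ sum to at most $6\Lambda^{d-3}\le6/\Lambda$.
Those with $|\mathbf k|_\infty>\Lambda^4$ sum to at most
$d\Lambda^{d-3}\le2/\Lambda$.
\end{proof}

The noise has little effect away from the zero of $w$. Indeed,
$|(\log w)'(u)|\le\beta/\|u\|$, and so
\begin{equation}\label{eq:lip}
  \|u\|\ge\Lambda^{-1/2},\quad\|u-u'\|\le\Lambda^{-1}
  \quad\Longrightarrow\quad|\log w(u)-\log w(u')|\le2\beta\Lambda^{-1/2}.
\end{equation}

\subsection*{Major arcs}

The $q$th Fourier coefficient of $w$ is
\[
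  \frac{(-1)^q\,\Gamma(1+\beta/2)^2}{\Gamma(1+\beta/2+q)\,\Gamma(1+\beta/2-q)}
  =O(|q|^{-1-\beta}).
\]
Hence, by \eqref{eq:osc}, the mean $z_j(t)=\Exp_Sw(\ell_jt)$ satisfies
\begin{equation}\label{eq:z}
  |z_j(t)-1|\le Cq_0^{-\beta}+Ce^{-S_j}\max_{1\le q\le q_0}\|qt\|^{-1}
  \qquad\text{for every }q_0\ge1 .
\end{equation}
For integers $0\le k\le l$, define the major and minor arcs by
\[
  \Maj_k=\bigl\{t:\|qt\|\le e^{-k/2}\text{ for some }1\le q\le e^{k/4}\bigr\},
  \qquad
  \Min_{k,l}=\T\setminus\bigcup_{k<k'\le l}\Maj_{k'} .
\]
Then $\Maj_0=\T$ and $|\Maj_k|\le2e^{-k/4}$. If $k-1<S_j\le k$ and
$t\notin\Maj_k$, then \eqref{eq:z} with $q_0=e^{k/4}$ gives
$z_j(t)\le1+Ce^{-cS_j}$. The product $\Xi=\prod_j(1+Ce^{-cS_j})$ is a function of
$S$ and is almost surely finite. We have
\begin{equation}\label{eq:minor}
  \Exp_S\cE_{k,l}(t)=\prod_{k<S_j\le l}z_j(t)\le\Xi
  \qquad\text{for }t\in\Min_{k,l},
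\end{equation}
and the bound remains true if some factors are omitted. The major arcs carry
little mass:

\begin{proposition}\label{prop:major}
Let $X_k=\int_{\Maj_k}\cE_{0,k}(t)\,dt$. Almost surely, $X_k\le e^{-k/10}$ for all
large $k$.
\end{proposition}

\begin{proof}
Choose $\epsilon\in(0,\frac12)$ with $2\theta\epsilon(1+2\beta)\le\frac18$. Then
choose an integer $q_0$ for which the first term on the right of \eqref{eq:z} is
at most $\epsilon/2$. Let
\[
  \mathfrak N_k=\{t:\|qt\|\le e^{-\epsilon k}\text{ for some }1\le q\le q_0\}.
\]
Almost surely $\Pi(s)\le2\theta s$ for all large $s$.

Suppose that $k$ is large and $t\notin\mathfrak N_k$. Then
$z_j(t)\le1+\epsilon$ when $S_j>2\epsilon k$, by \eqref{eq:z}, while always
$z_j(t)\le2^\beta$. Thus
\[
  \Exp_S\cE_{0,k}(t)\le(1+\epsilon)^{\Pi(k)}2^{\beta\Pi(2\epsilon k)}\le e^{k/8},
\]
and so $\Exp_S\int_{\Maj_k\setminus\mathfrak N_k}\cE_{0,k}\le2e^{-k/8}$. By Markov's
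inequality and the Borel--Cantelli lemma, applied given $S$, this integral is
eventually at most $\frac12e^{-k/10}$.

To handle $\mathfrak N_k$, fix an integer $J>2\theta/\epsilon$. The sum of
$\theta/\ell$ over the multiples $\ell$ of $q_0!$ diverges, so almost surely
infinitely many $\ell_j$ are divisible by $q_0!$. Take the first $J$ of them.
For each of these and every $t\in\mathfrak N_k$, we have
$w(\ell_jt)\le(2\pi\ell_je^{-\epsilon k})^\beta$. Hence there is a finite random
variable $Y$ such that, for all large $k$,
\[
  \sup_{t\in\mathfrak N_k}\cE_{0,k}(t)
  \le Ye^{-J\beta\epsilon k}\,2^{2\theta\beta k}\le1 .
\]
The set $\Maj_k\cap\mathfrak N_k$ then contributes at most $2e^{-k/4}$.
\end{proof}

\subsection*{Tilting}

Given $S$, let $Q$ be the law under which the $u_j$ are independent with density
$w$. This is Lebesgue measure tilted by the martingale $\cE$. That is, if an
event $G$ depends only on the coordinates with $r<S_j\le s$, then
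\begin{equation}\label{eq:tilt}
  Q(G)=\int\cE_{r,s}(u)\one{u\in G}\,du .
\end{equation}
Probabilities under $Q$ are random variables, since our events depend on $S$.

Under $Q$, the variable $\log w(u_j)$ has mean $1/\theta$ by \eqref{eq:beta}, and
it has variance $\sigma^2$. It has a density, and its moment generating function
is finite near zero. We have
\begin{equation}\label{eq:split}
  V_{0,s}=\Bigl(s-\frac{\Pi(s)}\theta\Bigr)+R_{\Pi(s)},
  \qquad R_k=\sum_{j\le k}\Bigl(\frac1\theta-\log w(u_j)\Bigr),
\end{equation}
where $R$ is a centered random walk independent of $S$.

\subsection*{Random walk bounds}

We use two classical theorems about a centered random walk $R$ with step
variance $\sigma^2$. The first is the Koml\'os--Major--Tusn\'ady (KMT) coupling
\cite{KMT}. If the steps have a finite moment generating function near zero,
then $R$ can be coupled to a Brownian motion $B$ so that, for each $D>0$ and
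some $C_D$,
\[
  \Pr\Bigl(\max_{k\le J}|R_k-\sigma B_k|>C_D\log J\Bigr)\le J^{-D},\qquad J\ge2 .
\]
The second is Stone's local limit theorem \cite{Stone}. If the steps are
nonlattice, then
$\sqrt J\,\Pr(R_J\in[x,x+1])-(2\pi\sigma^2)^{-1/2}e^{-x^2/(2\sigma^2J)}\to0$
uniformly in $x$.

\begin{proposition}\label{prop:wall}
There is a constant $C_0$ with the following property. Fix $\epsilon\in(0,1)$ and
$0<b_1<b_2$, and let $h=h(T)$ be deterministic with $C_0\log T\le h\le T^{1/3}$.
Then w.h.p.\ as $T\to\infty$,
\begin{align}
  Q\Bigl(\inf_{s\le T}V_{0,s}\ge-h\Bigr)&\le(T/h^2)^{-\gamma}\,T^{\epsilon},
  \label{eq:wallup}\\
  Q\Bigl(\inf_{s\le T}V_{0,s}\ge-C_0\log T,\
  b_1\sqrt T\le V_{0,T}\le b_2\sqrt T\Bigr)&\ge T^{-\gamma-\epsilon}.
  \label{eq:walllow}
\end{align}
The same bounds hold for the processes $s\mapsto V_{r,r+s}$ and
$s\mapsto-V_{r+T-s,r+T}$, for any deterministic $r=r(T)\ge0$.
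\end{proposition}

\begin{proof}
Use KMT to couple $R_k$ with $\sigma B_k$ and, independently, $S_k-k/\theta$ with
$-W_k/\theta=-\sigma\rho W_k$. We may regard $Q$ as the conditional law given
$(S,W)$. W.h.p., up to index $2\theta T+1$, the second coupling error, the gaps
of $S$, and the oscillations of $W$ on unit intervals are all at most $C\log T$.
The first coupling error and the oscillations of $B$ obey the same bound outside
an event of $Q$--probability at most $T^{-\gamma-2}$. Off these exceptional
events, \eqref{eq:split} gives
\[
  |V_{0,s}-\sigma(B_v-\rho W_v)|\le C\log T
  \qquad\text{for }s\le T,\quad\Pi(s)\le v\le\Pi(s)+1 .
\]
Take $C_0=C+\sigma$, with $C$ as in this display.

The event in \eqref{eq:wallup} now forces $B_v-\rho W_v\ge-2h/\sigma$ for all
$v\le\Pi(T)$. By Brownian scaling, this is the event in \eqref{eq:MM} with no
endpoint condition and with horizon $\sigma^2\Pi(T)/(4h^2)$. The rescaled $W$ is
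a standard Brownian motion. Because \eqref{eq:MM} is an almost sure limit,
w.h.p.\ its $o(1)$ term is small simultaneously for all horizons exceeding
$T^{1/4}$. It therefore applies to our random horizon. As $\Pi(T)/T\to\theta$,
this proves \eqref{eq:wallup}.

For \eqref{eq:walllow}, apply \eqref{eq:MM} with horizon $\Pi(T)$ and with a
window $(b_1',b_2')$ such that
$b_1<\sigma\sqrt\theta\,b_1'<\sigma\sqrt\theta\,b_2'<b_2$. Then subtract the
exceptional probability $T^{-\gamma-2}$.

Replacing $(B,W)$ by $(-B,-W)$ proves both bounds for $-V$. The last assertion
follows because the Poisson process is invariant under translation and
reflection.
\end{proof}

For $0\le r\le n$ and $h>0$, define
\[
  \cB_r(h)=\{u:V_{r,s}(u)\ge-h\text{ for all }s\in[r,n],\ V_{r,n}(u)\le h\}.
\]

\begin{proposition}\label{prop:ballot}
For any deterministic $r=r(n)\in[0,n/2]$, w.h.p.
\[
  Q(\cB_r(3m))\le n^{-a}m^{2a+1}.
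\]
\end{proposition}

\begin{proof}
Divide $(r,n]$ into three equal intervals. Their coordinates are independent
under $Q$. On $\cB_r(3m)$ we have $V_{r,s}\ge-3m$ on the first interval and
$-V_{s,n}\ge-6m$ on the last. By \eqref{eq:wallup}, w.h.p.\ each of these events
has $Q$--probability at most $C(n/m^2)^{-\gamma}n^{\delta/4}$. Given the outer
coordinates, the increment of $V$ over the middle interval must lie in a
specified interval of length $6m$. W.h.p.\ the middle interval contains at least
$cn$ points of $S$, so the local limit theorem bounds this probability by
$Cm/\sqrt n$. The product of the three bounds is $Cn^{-a}m^{2a}n^{\delta/2}$.
\end{proof}

\begin{proposition}\label{prop:bridge}
For all $b,L>0$ there is a $c=c(\theta,b,L)>0$ such that, for all large $J$ and all
$|x|\le L\sqrt J$,
\[
  Q\Bigl(R_J\in[x,x+1],\ \min_{k\le J}R_k\ge\min(0,x)-b\sqrt J\Bigr)\ge c/\sqrt J .
\]
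\end{proposition}

\begin{proof}
Let $J'=J-\lfloor\sqrt J\rfloor$. We have $|\sigma B_{J'}-x|\le\frac12J^{1/4}$ with
probability at least $cJ^{-1/4}$. Independently of its endpoint, $\sigma B$ stays
within $\frac14b\sqrt J$ of its chord on $[0,J']$ with probability at least $c$.
By KMT with $D=1$,
\[
  Q\Bigl(|R_{J'}-x|\le J^{1/4},\
  \min_{k\le J'}R_k\ge\min(0,x)-\tfrac12b\sqrt J\Bigr)\ge cJ^{-1/4}.
\]
From any such position, the remaining $\lfloor\sqrt J\rfloor$ steps end in
$[x,x+1]$ with probability at least $cJ^{-1/4}$, by the local limit theorem. By
Chernoff's bound, the probability that they ever move by more than
$\frac12b\sqrt J$ is $O(e^{-c\sqrt J})$.
\end{proof}

\section{Main theorem}\label{sec:main}

\subsection*{The one--point upper bound}

We first transfer Proposition~\ref{prop:ballot} to points of the minor arcs.

\begin{proposition}\label{prop:onepoint}
W.h.p., for every $t\in\Min_{m,n}$,
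\[
  \Exp_S\bigl[\cE_{m,n}(t)\one{\ell t\in\cB_m(2m)}\bigr]\le n^{-a}m^{2a+2}.
\]
\end{proposition}

\begin{proof}
Let $\Lambda=n^p$, and consider the indices with $m<S_j\le n$. Put
$k=\lceil S_j\rceil$, so that $t\notin\Maj_k$. For large $n$ we have
$\Lambda^4\le e^{k/4}$ and $\Lambda^3e^{-S_j}\le e^{-k/2}$. Hence $t$ is not
$(j,\Lambda)$--resonant. Let $u_j=\ell_jt+\zeta_j$, with independent
$\Lambda$--noises $\zeta_j$. By Proposition~\ref{prop:smooth}, given $S$ the vector
$u$ has density at most $(1+8/\Lambda)^{\Pi(n)}$, which is at most $2$ w.h.p.

If $\|\ell_jt\|\ge\Lambda^{-1/2}$ for all these $j$, then \eqref{eq:lip} gives
$\sum_j|\log w(u_j)-\log w(\ell_jt)|\le1$. In that case
\[
  \cE_{m,n}(t)\one{\ell t\in\cB_m(2m)}\le e\,\cE_{m,n}(u)\one{u\in\cB_m(3m)}.
\]
By \eqref{eq:tilt}, the right side has expectation at most $2e\,Q(\cB_m(3m))$.

Otherwise some factor $w(\ell_jt)$ is at most $C\Lambda^{-\beta/2}$. Sum over the
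choice of this factor and apply \eqref{eq:minor} to the others. This case
contributes at most $C\,\Pi(n)\,\Xi\,n^{-p\beta/2}$, which is at most $n^{-a}$
w.h.p.\ by \eqref{eq:mp}. Proposition~\ref{prop:ballot} completes the proof.
\end{proof}

\begin{proposition}\label{prop:upper}
W.h.p., $\max_t\cE_{0,n}(t)\le e^nn^{-a}m^{2a+6}$.
\end{proposition}

\begin{proof}
Classify points by the last major arc that contains them. For each integer
$l\ge0$, the sets $\Maj_k\cap\Min_{k,l}$ with $0\le k\le l$ partition $\T$. Let
$X_{k,l}$ be the integral of $\cE_{0,l}$ over $\Maj_k\cap\Min_{k,l}$. By
\eqref{eq:minor}, $\Exp[X_{k,l}\mid\cF_k]\le\Xi X_k$, and so
$\Pr(X_{k,l}>y\,\Xi X_k)\le1/y$ for $y>0$. By a union bound, w.h.p.
\[
  X_{k,l}\le n^3\,\Xi X_k\quad(k\le l\le n),\qquad
  X_{k,m}\le(k+1)^2\sqrt m\,\Xi X_k\quad(k\le m).
\]
Summing over $k$ and using Proposition~\ref{prop:major}, we get that w.h.p.
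\begin{equation}\label{eq:masses}
  \max_{l\in\{0,\dots,n\}}\int_\T\cE_{0,l}\le n^4,\qquad
  \int_\T\cE_{0,m}\le m,\qquad
  \int_{\T\setminus\Min_{m,n}}\cE_{0,n}\le n^{-a}.
\end{equation}

The function $\cE_{0,l}$ is a constant times $|P|^\beta$ for a polynomial $P$ of
degree $d_l=\sum_{S_j\le l}\ell_j$. By \eqref{eq:size}, $\Exp d_l\le2\theta e^l$.
So w.h.p.\ $d_l\le n^2e^l$ for all $l\le n$, and $d_n\le me^n$. Also, w.h.p.\ no
interval $(l,l+1]$ with $l\le n$ contains more than $\log n$ points of $S$.
Combining these facts with \eqref{eq:bernstein}, the first bound in
\eqref{eq:masses} and $w\le2^\beta$, we find that w.h.p.
\begin{equation}\label{eq:apriori}
  \cE_{0,s}(t)\le n^Ce^s\qquad\text{for all }t\in\T\text{ and all real }s\in[0,n].
\end{equation}

Assume \eqref{eq:masses} and \eqref{eq:apriori}. Suppose that
$\cE_{0,m}(t)\ge n^{-a}$ and $\cE_{0,n}(t)\ge n^{-a}e^n$. From
\[
  V_{m,s}(t)=s-m-\log\cE_{0,s}(t)+\log\cE_{0,m}(t)
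\]
we get $V_{m,s}(t)\ge-m-C\log n$ for $s\in[m,n]$, and $V_{m,n}(t)\le C\log n$.
Thus $\ell t\in\cB_m(2m)$ for large $n$. It follows that
\begin{align*}
  I&:=\int_\T\cE_{0,n}(t)\one{\cE_{0,n}(t)\ge n^{-a}e^n}\,dt\\
  &\le n^{-a}+n^{-a}\int_{\Min_{m,n}}\cE_{m,n}(t)\,dt
  +\int_{\Min_{m,n}}\cE_{0,m}(t)\,\cE_{m,n}(t)\one{\ell t\in\cB_m(2m)}\,dt .
\end{align*}
By \eqref{eq:minor}, \eqref{eq:masses} and Proposition~\ref{prop:onepoint},
w.h.p.\ the conditional expectation of the last line given $\cF_m$ is at most
$n^{-a}(1+\Xi+m^{2a+3})$. Markov's inequality gives $I\le n^{-a}m^{2a+4}$ w.h.p.

If $\max_t\cE_{0,n}(t)<2^\beta n^{-a}e^n$, there is nothing to prove. Otherwise
\eqref{eq:bernstein} gives $I\ge2^{-\beta}\max_t\cE_{0,n}(t)/(2\pi me^n)$, and the
claim follows.
\end{proof}

\subsection*{The barrier event and the lower bound}

With $C_0$ as in Proposition~\ref{prop:wall}, set
\[
  A=11p+C_0+2a+2\gamma+4,\qquad r=A\log m .
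\]
The constant $A$ does not depend on $\delta$. From now on, $j$ ranges over the
indices with $r<S_j\le n$. Define a barrier by
\[
  \barr(s)=
  \begin{cases}
    -C_0\log m, & r< s\le r+m,\\
    \frac12\sqrt m, & r+m<s\le n-m,\\
    a\log n-C_0\log m, & n-m<s\le n .
  \end{cases}
\]
Call these three ranges the early, middle and late zones. Put $\Lambda_j=n^p$ if
$S_j$ is in the middle zone, and $\Lambda_j=m^p$ otherwise. We say that a point
or a pair \emph{resonates at $j$} if it is $(j,\Lambda_j)$--resonant. We work on
the event, which holds w.h.p., that $\Pi(r)\le2\theta r$, that
$\Pi(n)\le2\theta n$, and that the early and late zones each contain at most
$2\theta m$ points of $S$. On this event
\begin{equation}\label{eq:sumLambda}
  \sum_j\Lambda_j^{-1/2}\le C\bigl(m^{1-p/2}+n^{1-p/2}\bigr)\to0 .
\end{equation}

The barrier event is
\[
  \cA=\left\{u:\
  \begin{aligned}
    &V_{r,s}(u)\ge\barr(s)\text{ for all }s\in(r,n];\\
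    &V_{r,r+m}(u)\le2\sqrt m,\quad V_{r,n}(u)\le a\log n+1;\\
    &\|u_j\|\ge\Lambda_j^{-1/2}\text{ for all }j
  \end{aligned}\right\}.
\]
For large $n$, the first two lines imply
\begin{equation}\label{eq:AinB}
  \cA\subset\cB_{r+m}(3m).
\end{equation}

Next we choose the points $t$ over which to search. Let
$C_1=8\theta\int_\T|\log w|$. Let $\cD$ be the set of $t\in\T$ that resonate at no
$j$ and satisfy $\log\cE_{0,r}(t)\ge-C_1r$. This set is determined by $\cF_r$.
Since $\int_\T|\log\cE_{0,r}|\le\Pi(r)\int_\T|\log w|$, the second condition
excludes measure at most $\frac14$. By Proposition~\ref{prop:smooth}, the first
excludes measure at most $Cm^{11p+1}e^{-r}+Cn^{11p+1}e^{-m}$, which tends to zero.
So $|\cD|\ge\frac12$ for large $n$.

Let $\zeta=(\zeta_j)$ be a sequence of independent $\Lambda_j$--noises, and let
$\Exp_\zeta$ denote the average over $\zeta$ alone. Define
\begin{equation}\label{eq:Z}
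  F(u)=\cE_{r,n}(u)\one{u\in\cA},\qquad
  Z=\int_{\cD}\Exp_\zeta F(\ell t+\zeta)\,dt .
\end{equation}
If $Z>0$, then there are $t\in\cD$ and $u\in\cA$ with
$\|u_j-\ell_jt\|\le1/\Lambda_j$ for all $j$. By \eqref{eq:lip} and
\eqref{eq:sumLambda}, $\log\cE_{r,n}(t)\ge\log\cE_{r,n}(u)-1$. Hence
\begin{equation}\label{eq:Zpos}
  Z>0\quad\Longrightarrow\quad
  \log\max_t\cE_{0,n}(t)\ge n-a\log n-(C_1+1)r-2 .
\end{equation}
We will show that $Z>0$ w.h.p.\ by computing two moments of $Z$ given $\cF_r$.

\subsection*{One point lower bound}

Let $t\in\cD$. By Proposition~\ref{prop:smooth} and \eqref{eq:sumLambda}, the
density of $\ell t+\zeta$ given $\cF_r$ is $1+o(1)$, uniformly in $t$ and in its
argument. By \eqref{eq:tilt},
\begin{equation}\label{eq:first}
  \Exp[Z\mid\cF_r]=(1+o(1))\,|\cD|\,Q(\cA).
\end{equation}

\begin{proposition}\label{prop:QA}
W.h.p., $Q(\cA)\ge n^{-a}m^{-2\gamma-1}$.
\end{proposition}

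\begin{proof}
Fix $L\ge1$, and consider the events
\begin{align*}
  G_1&=\Bigl\{\inf_{r\le s\le r+m}V_{r,s}\ge-C_0\log m,\quad
     V_{r,r+m}\in[\sqrt m,2\sqrt m]\Bigr\},\\
  G_2&=\Bigl\{\inf_{r+m\le s\le n/3}V_{r+m,s}\ge-C_0\log n,\quad
     V_{r+m,n/3}\in[L\sqrt n,2L\sqrt n]\Bigr\},\\
  G_3&=\Bigl\{\inf_{2n/3\le s\le n-m}(-V_{s,n-m})\ge-C_0\log n,\quad
     -V_{2n/3,n-m}\in[L\sqrt n,2L\sqrt n]\Bigr\},\\
  G_4&=\Bigl\{\inf_{n-m\le s\le n}(-V_{s,n})\ge-C_0\log m,\quad
     -V_{n-m,n}\in[\sqrt m,2\sqrt m]\Bigr\}.
\end{align*}
Add to $G_1$ and $G_4$ the conditions $\|u_j\|\ge\Lambda_j^{-1/2}$ for the early
and late zones respectively. This lowers their probabilities by at most
$Cm^{1-p/2}\le Cm^{-\gamma-2}$. The four events depend on disjoint sets of
coordinates. By \eqref{eq:walllow} with a small enough $\epsilon$, w.h.p.
\begin{equation}\label{eq:four}
  Q(G_1\cap G_2\cap G_3\cap G_4)\ge n^{-2\gamma}m^{-2\gamma-1/2}.
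\end{equation}

Fix the coordinates with $S_j\notin(n/3,2n/3]$ so that all four events occur.
For large $n$, both
\[
  y=V_{r,n/3}\qquad\text{and}\qquad y'=a\log n-V_{2n/3,n}
\]
lie in $[L\sqrt n,3L\sqrt n]$. For $s\in[n/3,2n/3]$, write
\[
  V_{n/3,s}=g(s)+R'_{\Pi(s)-\Pi(n/3)},\qquad
  g(s)=s-\frac n3-\frac{\Pi(s)-\Pi(n/3)}\theta .
\]
Here $R'$ is a copy of $R$, run for $J=\Pi(2n/3)-\Pi(n/3)$ steps, and w.h.p.\
$\theta n/6\le J\le\theta n$. By Doob's inequality,
$\sup|g|\le\frac14L\sqrt n$ outside an event of probability at most $C/L^2$.
Assume these bounds, and put $x=y'-y-g(2n/3)$. By
Proposition~\ref{prop:bridge}, with conditional $Q$--probability at least
$c(\theta,L)/\sqrt n$,
\[
  R'_J\in[x,x+1]\qquad\text{and}\qquad
  \min_{k\le J}R'_k\ge\min(0,x)-\tfrac14L\sqrt n .
\]

We check that the resulting path respects the barrier. The first of these two
conditions gives $V_{r,n}\in[a\log n,a\log n+1]$. The second gives
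\[
  V_{r,s}\ge\min(y,y')-\tfrac34L\sqrt n\ge\tfrac14L\sqrt n
  \qquad\text{for }s\in[n/3,2n/3].
\]
On the rest of the middle zone, $V_{r,s}\ge\sqrt m-C_0\log n\ge\frac12\sqrt m$.
For $s\le n/3$ this follows from $G_1\cap G_2$. For $s\ge2n/3$ it follows from
$G_3\cap G_4$ and the identity $V_{r,s}=V_{r,n}-V_{s,n}$. The same identity and
$G_4$ give the barrier in the late zone, and $G_1$ gives it in the early zone.

The only remaining requirement of $\cA$ is that $\|u_j\|\ge n^{-p/2}$ in the
middle zone. This fails with $Q$--probability at most
$Cn^{1-p/2}\le Cn^{-2a-1}$. So, with probability at least $1-C/L^2-o(1)$,
\[
  Q(\cA)\ge c(\theta,L)\,n^{-a}m^{-2\gamma-1/2}-Cn^{-2a-1}\ge n^{-a}m^{-2\gamma-1}.
\]
Since $L$ is arbitrary, the proof is complete.
\end{proof}

\subsection*{Two point bound}

Let $\zeta'$ be an independent copy of $\zeta$. For $t,t'\in\cD$, put
$u=\ell t+\zeta$ and $u'=\ell t'+\zeta'$, and define
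\[
  \Phi(t,t')=\Exp[F(u)F(u')\mid\cF_r].
\]
Then $\Exp[Z^2\mid\cF_r]=\iint_{\cD^2}\Phi$.

Suppose that the pair $(t,t')$ resonates at some index, and let $j$ be the last
such index. We treat $S_j$ as the branching time of the pair, whatever integer
relation causes the resonance. Up to that time, the barrier bounds the weight of
$u'$. Together with \eqref{eq:AinB}, this gives
\[
  F(u')\le e^{S_j-r-\barr(S_j)}\,\cE_{S_j,n}(u')\times
  \begin{cases}
    \one{u'\in\cB_{r+m}(3m)}, & S_j\le r+m,\\
    1, & S_j>r+m .
  \end{cases}
\]
The right side involves only the $u'_k$ with $k>j$. Apply
Proposition~\ref{prop:smooth} with $d=1$ for $k\le j$, which is allowed because
$t\in\cD$, and with $d=2$ for $k>j$. It shows that the joint density of $u$ and
$(u'_k)_{k>j}$ is at most $\prod_k(1+8/\Lambda_k)\le2$. By \eqref{eq:tilt},
\begin{equation}\label{eq:crude}
  \Phi(t,t')\le2\,Q(\cA)\,e^{S_j-r-\barr(S_j)}\times
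  \begin{cases}
    Q(\cB_{r+m}(3m)), & S_j\le r+m,\\
    1, & S_j>r+m .
  \end{cases}
\end{equation}

\subsection*{Fine estimate}

Suppose instead that $(t,t')$ resonates at no index. Then
Proposition~\ref{prop:smooth} applies with $d=2$ at every index, and the joint
density of $(u,u')$ is at most $\prod_k(1+8/\Lambda_k)=1+o(1)$. Hence, uniformly
over such pairs,
\begin{equation}\label{eq:fine}
  \Phi(t,t')\le(1+o(1))\,Q(\cA)^2 .
\end{equation}

\subsection*{The second moment}

The pairs whose last resonance is at $j$ have measure at most
$18\Lambda_j^{11}e^{-S_j}$. This cancels the factor $e^{S_j}$ in
\eqref{eq:crude}. Sum over $j$ in the early, middle and late zones, using
Proposition~\ref{prop:ballot} in the early zone. W.h.p., the resonant pairs
contribute at most
\[
  C\,Q(\cA)\,e^{-r}\Bigl(m^{11p+1+C_0}\,n^{-a}m^{2a+1}
  +n^{11p+1}e^{-\sqrt m/2}+m^{11p+1+C_0}\,n^{-a}\Bigr)
\]
to $\iint_{\cD^2}\Phi$. For large $n$, the first term in the bracket is the
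largest. We have $e^{-r}=m^{-A}$, and w.h.p.\ $n^{-a}\le m^{2\gamma+1}Q(\cA)$ by
Proposition~\ref{prop:QA}. The contribution is therefore at most
\[
  C\,Q(\cA)^2\,m^{11p+C_0+2a+2\gamma+3-A}=C\,Q(\cA)^2/m .
\]
Use \eqref{eq:fine} for the other pairs, and recall that $|\cD|\ge\frac12$. We
obtain, w.h.p.,
\[
  \Exp[Z^2\mid\cF_r]\le(1+o(1))\,|\cD|^2\,Q(\cA)^2 .
\]
By \eqref{eq:first} and the Cauchy--Schwarz inequality, w.h.p.
\begin{equation}\label{eq:PZ}
  \Pr(Z>0\mid\cF_r)\ge\frac{\Exp[Z\mid\cF_r]^2}{\Exp[Z^2\mid\cF_r]}\ge1-o(1).
\end{equation}

\subsection*{Proof of main theorem}

Proposition~\ref{prop:upper}, \eqref{eq:Zpos} and \eqref{eq:PZ} show that w.h.p.
\[
  -(C_1+1)A\log m-2\le\log\max_t\cE_{0,n}(t)-n+a\log n\le(2a+6)\log m .
\]
Here $\log m=\delta\log n+o(1)$, and the constants $C_1$, $A$ and $a$ do not depend
on $\delta$. Since $\delta\in(0,\frac14)$ is arbitrary, \eqref{eq:goal} holds.
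Proposition~\ref{prop:reduce} then gives \eqref{eq:main}.

Under the Ewens measure, $(K_N-\theta\log N)/\sqrt{\theta\log N}$ converges in law
to a standard normal variable (see \cite{ABTbook}). By \eqref{eq:beta},
$(1+\theta\lambda_*)/\beta=\theta\lambda'(\beta)$. So \eqref{eq:main} can be written
as
\[
  M_N-\theta\lambda'(\beta)\log N
  =\frac{\lambda_*}\beta\,(K_N-\theta\log N)-\frac{a+\varepsilon_N}\beta\log\log N .
\]
Dividing by $\sqrt{\log N}$ proves \eqref{eq:clt}. \qed

\end{document}
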